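# The commuting scheme is normal and Cohen–Macaulay in every pretty good characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the commuting schemes of a connected reductive group and of its Lie algebra are normal and Cohen–Macaulay whenever the characteristic is zero or pretty good. This is the Artin–Hochster conjecture in the general form stated by Sempliner and Yang. For matrices it holds over every field and over $\mathbb Z$. We also show that the variety of commuting pairs of large matrices does not have rational singularities in characteristic zero, and is not $F$-pure in any positive characteristic.

## 1. Results

Let $G$ be a connected reductive group over a field $k$ of characteristic $p\ge0$, with Lie algebra $\mathfrak g$. Write $gx$ for $\mathrm{Ad}(g)x$. Consider

$$\mathfrak C_{\mathfrak g}=\{(x,y)\in\mathfrak g^2:[x,y]=0\},\qquad \mathfrak C_G=\{(g,h)\in G^2:gh=hg\},$$
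$$\mathfrak M=\{(g,x)\in G\times\mathfrak g:gx=x\},$$

with the scheme structures given by these equations. Put $\mathfrak C_n=\mathfrak C_{\mathfrak{gl}_n}$.

A prime $p$ is *pretty good* for $G$ if it is good and neither $X^*/\mathbb Z\Phi$ nor $X_*/\mathbb Z\Phi^\vee$ has $p$-torsion, where $(X^*,\Phi,X_*,\Phi^\vee)$ is the root datum [H]. Every prime is pretty good for $GL_n$. The Artin–Hochster conjecture, in the form [SY, Conjecture 1.1], says that $\mathfrak C_{\mathfrak g}$ is normal and Cohen–Macaulay (CM) in pretty good characteristic.

**Previous results.** Thompson and Hreinsdóttir treated $\mathfrak C_3$ and $\mathfrak C_4$ (see [SY]). In characteristic zero, Ginzburg proved that the normalization of the commuting variety is CM [G1], and Li–Nadler–Yun proved that the ring of invariant functions is reduced [LNY].

The best general result is due to Sempliner and Yang [SY, Theorem 1.2]. Using categorical local Langlands, they prove that $\mathfrak C_{\mathfrak g}$ and $\mathfrak C_G$ are normal and CM if $p=0$, or if $p$ exceeds the Coxeter numbers of all simple factors, with $p\ne19$ for $E_7$ and $p\ne31$ for $E_8$. Under a further assumption, their method reaches all $p$ not dividing the order of the Weyl group.

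Goyal treats $\mathfrak g_2$ in characteristic zero [Go]. The earlier preprints [Ch] (characteristic zero) and [SXY] ($\mathfrak{gl}_n$, including positive characteristic) announce proofs by other methods. I have not verified these two preprints and do not use them; [SY] describes the conjecture as previously open for $\mathfrak{gl}_n$, $n>4$.

**Theorem A.** *If $p$ is zero or pretty good for $G$, then $\mathfrak C_{\mathfrak g}$ and $\mathfrak C_G$ are normal and Cohen–Macaulay.*

This settles [SY, Conjecture 1.1]. The cases beyond [SY] include all $p\le n$ for $GL_n$, all odd $p$ up to the Coxeter number in types $B,C,D$, and $7\le p\le31$ for $E_8$.

**Corollary B.** *For generic $n\times n$ matrices $X,Y$, the ring $\mathbb Z[X,Y]/(XY-YX)$ is a normal CM domain and is free over $\mathbb Z$. In particular, the Hilbert series of $\mathfrak C_n$ is the same over all fields.*

One might expect more. Stark conjectured that Quot schemes of points on smooth surfaces, which are locally modelled on $\mathfrak C_n$, have rational singularities [St, Conjecture 3.1]. Kadyrsizova proved that $\mathfrak C_3$ is $F$-pure [Ka]. Both properties fail for large $n$.

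**Theorem C.** *Let $k$ be algebraically closed.*

1. *If $p=0$ and $n\ge21$, then $\mathfrak C_n$ does not have rational singularities. Neither does $\mathrm{Quot}^n_S(\mathcal E)$, for any smooth surface $S$ and locally free $\mathcal E$ of rank at least $n$.*
2. *If $p>0$ and $n\ge22$, then $\mathfrak C_n$ is not $F$-injective. Hence it is neither $F$-pure nor $F$-rational.*

**Method.** One step in the proof of Theorem A has a parallel in Ginzburg's paper on parabolic induction [G2]. He studies $\mathcal D(G)/\mathcal D(G)\,\mathrm{ad}\,\mathfrak g$, a quantization of $\mathfrak M$, through an integral kernel built from the Grothendieck–Springer map $\pi$. He shows that this kernel is concentrated in one degree, cyclic, and flat over the maximal torus.

The direct commutative analogue of his main flatness theorem is false [G2, Remarks 2.7]. In §3 we filter the kernel of $\pi^*\pi_*$ by the Weyl group and show that each piece has the same three properties. In §4 we degenerate $G\times\mathfrak M$ to a fibre product built from two copies of this kernel. The three properties make that fibre product reduced and CM.

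The degeneration is the one underlying the De Concini–Procesi compactification. Knutson used a related degeneration of commuting matrices [Kn]. Lemma 3.1 adapts ideas from the theory of exotic t-structures [BM, MR]. Theorem C is analogous to Scala's results on isospectral Hilbert schemes [Sc].

## 2. Notation and quoted results

We may assume that $k$ is algebraically closed. Call $G$ *basic* if it is $GL_n$ with $n\ge2$, or if it is simple, simply connected and not of type $A$, with $p$ zero or good. **Until §5.2, $G$ is basic.**

Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. The roots of $B$ are positive. Let $W$ be the Weyl group and $\Lambda=X^*(T)$. Put $d=\dim G$, $r=\dim T$ and $N=|\Phi^+|$. Root subgroups and root vectors are $u_\alpha$ and $e_\alpha$. The Cartan component of $x\in\mathfrak g$ is $x_{\mathfrak t}$.

Let $\mathfrak t_{\rm reg}\subset\mathfrak t$ be the set where no root vanishes. For $\alpha>0$, let $\mathfrak t_\alpha$ be the set where no positive root other than $\alpha$ vanishes.

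Put $\mathcal B=G/B$ and $\mathcal O(\lambda)=G\times^Bk_{-\lambda}$. Fix $\rho\in\Lambda$ pairing to $1$ with every simple coroot. Let

$$X=\{(x,gB):g^{-1}x\in\mathfrak b\},\qquad \pi(x,gB)=x,\qquad \nu(x,gB)=(g^{-1}x)_{\mathfrak t}.$$

The variety $X$ is smooth of dimension $d$, with trivial canonical bundle. Over the regular semisimple locus $\mathfrak g_{rs}$, the map $\pi$ is the $W$-cover $G/T\times\mathfrak t_{\rm reg}\to\mathfrak g_{rs}$.

Let $Z=X\times_{\mathfrak g}X$ be the Steinberg variety, with maps $\nu_1,\nu_2:Z\to\mathfrak t$. Its part over the orbit of $(B,wB)$ is

$$Z_w^\circ=G\times^{B\cap wBw^{-1}}(\mathfrak b\cap w\mathfrak b).$$

This has dimension $d$ and is smooth over $\mathfrak t$. So the reduced closures $Z_w$ are the components of $Z$, and all fibres of $\nu_1$ have dimension $d-r$. On $Z_w$ we have $\nu_2=w^{-1}\nu_1$. The component $Z_1$ is the diagonal $\Delta$.

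The scheme $Z$ is cut out of $X\times X$ by $d$ functions and is smooth over $\mathfrak g_{rs}$. Hence it is a reduced complete intersection.

A *kernel* is an object of $D^b\mathrm{Coh}(X\times X)$ supported on $Z$. With all functors derived, put

$$K(F)=p_{1*}(K\otimes p_2^*F),\qquad K\star L=p_{13*}(p_{12}^*K\otimes p_{23}^*L).$$

We use five known facts.

**(F1)** [J, H] There is a $G$-isomorphism $\mathfrak g\cong\mathfrak g^*$. Centralizers of elements of $\mathfrak g$ are smooth, and each fibre of $\mathfrak g\to\mathfrak t/W$ is a finite union of orbits. The positive roots are nonzero and pairwise non-proportional on $\mathfrak t$, and $[e_\alpha,e_{-\alpha}]\ne0$. In particular, the complement of $\bigcup_\alpha\mathfrak t_\alpha$ has codimension at least two.

**(F2)** [BaR, §9.3] There is a conjugation-equivariant morphism $\phi:G\to\mathfrak g$ with $\phi(1)=0$ that is étale at $1$.

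**(F3)** For dominant $\lambda$ and $i>0$, we have $H^i(X,\mathcal O(\lambda))=0$.

For $T^*\mathcal B$ this is [KLT, Theorem 2], or [Br] if $p=0$. It follows for $X$ because each $\mathrm{Sym}^j\mathfrak b^*$ has a finite $B$-filtration by symmetric powers of $(\mathrm{Lie}\,U)^*$.

**(F4)** Put $\delta_w=\prod_{\alpha>0,\ w^{-1}\alpha>0}\alpha$, of degree $N-\ell(w)$. There are $\xi_w\in k[\mathfrak t\times\mathfrak t]$ such that

$$\xi_w(t,w^{-1}t)=\pm\delta_w(t),\qquad \xi_w(t,v^{-1}t)=0\ \text{ unless } v\le w.$$

Indeed, $p$ is not a torsion prime, so $k[\mathfrak t\times\mathfrak t]$ surjects onto the torus-equivariant cohomology of the complex flag variety with coefficients in $k$ [D]. Take for $\xi_w$ a lift of the class of $\overline{BwB/B}$. The displayed formulas are its restrictions to fixed points.

**(F5)** Let $\mathbb B$ be the braid group of $W_{\rm aff}=W\ltimes\Lambda$. It has generators $T_x$ for $x\in W_{\rm aff}$, with $T_{xy}=T_xT_y$ when lengths add. Write $t_\lambda$ for the translation by $\lambda$. There is a homomorphism from $\mathbb B$ to the group of isomorphism classes of invertible kernels, with

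$$T_s=\mathcal O_{Z_s},\qquad T_s^{-1}=\mathcal O_{Z_s}(-\rho,\rho-\alpha),\qquad T_{t_\lambda}=\mathcal O_\Delta(\lambda)$$

for simple $s=s_\alpha\in W$ and dominant $\lambda$. The braid relations among these $T_s$ hold $G\times\mathbb G_m$-equivariantly, where $\mathbb G_m$ dilates $\mathfrak g$.

This is [BR, Theorems 1.3.1 and 1.3.2, and their proof in §1.5]. The only primes excluded there are $2$ for $F_4$ and $3$ for $G_2$. For the passage from $SL_n$ to $GL_n$, and for the conventions on $\mathbb B$, see [MR, §§2.1–2.2].

## 3. The filtration of the Steinberg kernel

### 3.1. Simple reflections

Let $s=s_\alpha$ be simple, with minimal parabolic $P_s$. Then $Z_s$ is a divisor in the $\mathbb P^1$-bundle $X\times_{G/P_s}\mathcal B\to X$.

Take the two flags to be $B$ and $u_{-\alpha}(c)B$, and let $b$ be the $e_\alpha$-coordinate of $x\in\mathfrak b$. The vector field of $x$ on $P_s/B$ is $\pm c(\alpha(x_{\mathfrak t})+bc)\partial_c$. So $Z_s$ has the equation

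$$\alpha(x_{\mathfrak t})+bc=0.$$

The diagonal in $\mathcal B\times_{G/P_s}\mathcal B$ has ideal $\mathcal O(-\rho,\rho-\alpha)$. Hence $Z_s$ has ideal $\mathcal O(\rho,-\rho)$, with generator linear in $x$. This ideal has degree $-1$ on the fibres, so $p_{1*}\mathcal O_{Z_s}=\mathcal O_X$. By symmetry the same holds for $p_2$. The projection formula now gives

$$T_s(\mathcal O_X)\cong\mathcal O_X,\qquad R\Gamma(T_s(F))\cong R\Gamma(F),\qquad \mathcal O_Z\star T_s\cong\mathcal O_Z.\tag{1}$$

For the last isomorphism, note that $\mathcal O_Z$ is a derived pullback from $X\times\mathfrak g$, and that $\pi p_1=\pi p_2$ on $Z_s$.

Let $D\subset Z_s$ be the divisor where the two flags agree. It is the subscheme $\{\alpha\nu=0\}$ of $\Delta$, and $T_s^{-1}=\mathcal O_{Z_s}(-D)$. So there is an exact sequence

$$0\to T_s^{-1}\to T_s\to\mathcal O_\Delta/(\alpha\nu)\to0.\tag{2}$$

The equation also shows that $p_1:Z_s\to X$ is the blow-up of a smooth subvariety of codimension two. Its exceptional divisor $E$ satisfies $D+E=\mathrm{div}(\alpha\nu_1)$. Hence $\omega_{Z_s}\cong\mathcal O(E)\cong T_s^{-1}$.

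Put $\mathbb D=R\mathcal Hom(-,\mathcal O_{X\times X})[d]$. Since $\omega_X$ is trivial, Grothendieck duality gives $\mathbb D(K\star L)\cong\mathbb DK\star\mathbb DL$. Therefore, for $w\in W$,

$$\mathbb DT_w\cong(T_{w^{-1}})^{-1}.\tag{3}$$

Also $\mathbb D\mathcal O_Z\cong\mathcal O_Z$, by the Koszul resolution.

### 3.2. A vanishing lemma

**Lemma 3.1.** *For $v,w\in W$, the kernel $T_v^{-1}\star T_w$ has no cohomology sheaves in positive degrees.*

*Proof.* Let $\mathcal P\subset D^b\mathrm{Coh}(X)$ be the smallest class that contains all $T_x(\mathcal O_X)$, $x\in W_{\rm aff}$, and is closed under extensions and the shift $[1]$.

By (1), $R\Gamma(T_x(\mathcal O_X))$ depends only on the double coset $WxW$. This coset contains a dominant translation. So by (F3), every $F\in\mathcal P$ has $H^i(X,F)=0$ for $i>0$.

Next we show that every $T_y$ preserves $\mathcal P$. This is clear if $\ell(y)=0$, so it suffices to treat simple reflections $s$. If $s\in W$, then (2) shows that $T_s(F)$ is an iterated extension of $T_s^{-1}(F)$, $F$ and $F[1]$.

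The same holds for the affine simple reflection, because its generator is conjugate in $\mathbb B$ to a finite one. Indeed, the affine node is joined to a finite node by a simple edge, except in the diagrams $\tilde A_1$ and $\tilde C_n$. In those diagrams an element of length zero moves it to a finite node.

Now take $F=T_x(\mathcal O_X)$. If $sx>x$, then $T_s(F)=T_{sx}(\mathcal O_X)$. Otherwise $T_s^{-1}(F)=T_{sx}(\mathcal O_X)$. In both cases $T_s(F)\in\mathcal P$, as required.

Put $K=T_v^{-1}\star T_w$ and let $\lambda$ be regular dominant. Then $\ell(t_\lambda v^{-1})=\ell(t_\lambda)-\ell(v)$ by [MR, Lemma 2.4], so $T_{t_\lambda}T_v^{-1}=T_{t_\lambda v^{-1}}$. Therefore

$$R\Gamma(X\times X,K\otimes\mathcal O(\lambda,\lambda))=R\Gamma\big(X,\,T_{t_\lambda v^{-1}}T_wT_{t_\lambda}(\mathcal O_X)\big)$$

vanishes in positive degrees. The variety $X\times X$ is projective over an affine scheme. Taking $\lambda$ to be a large multiple of $\rho$, Serre's theorems give $\mathcal H^i(K)=0$ for $i>0$. ∎

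### 3.3. The components

List $W$ as $w_1,\dots,w_m$ in order of non-decreasing length, and write $\xi_i=\xi_{w_i}$. Regard $\xi_i$ as a function on $Z$ via $(\nu_1,\nu_2)$. Let $F_i\subset\mathcal O_Z$ be the ideal of $\bigcup_{j>i}Z_{w_j}$. Thus $F_0=0$ and $F_m=\mathcal O_Z$, and restriction embeds $F_i/F_{i-1}$ in $\mathcal O_{Z_{w_i}}$.

**Proposition 3.2.** *Each $Z_w$ is CM and flat over $\mathfrak t$, and $F_i=(\xi_1,\dots,\xi_i)$ for all $i$.*

For $p=0$ or $p$ above the Coxeter number, the CM property is due to Bezrukavnikov–Riche [BR, §2], who use modular representation theory.

*Proof.* **Step 1: $T_w$ is a CM sheaf.** By Lemma 3.1 and (3), both $T_w$ and $\mathbb DT_w$ lie in degrees $\le0$. Since $Z$ has codimension $d$, the functor $\mathbb D$ takes kernels in degrees $\le0$ to kernels in degrees $\ge0$. So both are sheaves, which means that $T_w$ is CM of dimension $d$.

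Convolving $\mathcal O_Z\to\mathcal O_\Delta$ with $T_w$ and using (1) gives a $G\times\mathbb G_m$-equivariant map

$$\epsilon_w:\mathcal O_Z\to T_w.$$

Over $\mathfrak g_{rs}$, convolution with $T_w$ is pullback by a deck transformation. So there $\epsilon_w$ identifies $T_w$ with $\mathcal O_{Z_w}$. A CM sheaf has no embedded points, so we obtain inclusions

$$\mathcal O_{Z_w}\subset T_w\subset k(Z_w).$$

By Serre's condition $S_2$, any rational function that is regular in codimension one on an open subset of $Z_w$ is a section of $T_w$ there.

**Step 2: $F_i/F_{i-1}\subset\delta_wT_w$ for $w=w_i$.** Here $\delta_w$ is pulled back by $\nu_1$. Let $f$ be a local section of $F_i$. We must show that $f/\delta_w$ is regular at each codimension one point of $Z_w$.

Such a point lies over some $\mathfrak t_\alpha$, because the fibres of $\nu_1$ have dimension $d-r$. If $w^{-1}\alpha<0$, then $\delta_w$ is a unit there. So assume $w^{-1}\alpha>0$.

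For $U'=U$ and for $U'=U\cap wUw^{-1}$, the action map

$$U'\times^{U_\alpha}(\mathfrak t_\alpha+ke_\alpha)\to\mathfrak t_\alpha+\mathrm{Lie}\,U'$$

is an isomorphism. Indeed, in root coordinates ordered by height it is triangular, with diagonal entries $1$ and $-\beta(t)$ for $\beta\ne\alpha$.

Hence $p_1:Z_w^\circ\to X$ is an isomorphism over $\mathfrak t_\alpha$. A section of a separated morphism is closed, so over $\mathfrak t_\alpha$ we have

$$Z_w=Z_w^\circ=G\times^{TU_\alpha}(\mathfrak t_\alpha+ke_\alpha).$$

In this smooth variety $\{\alpha=0\}$ is a reduced divisor. Its general point is conjugate to $(t+e_\alpha,B,wB)$ with $\alpha(t)=0$.

This point lies in $Z_{s_\alpha w}$. To see this, take $t'\in\mathfrak t_{\rm reg}$ and $u=u_\alpha(-1/\alpha(t'))$. Then $Z_{s_\alpha w}$ contains

$$u\cdot(t',B,s_\alpha wB)=(t'+e_\alpha,\ B,\ u_{-\alpha}(\pm\alpha(t'))wB),$$

and we let $t'$ tend to $t$.

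Since $\ell(s_\alpha w)>\ell(w)$, the function $f$ vanishes on $Z_{s_\alpha w}$, and hence on the divisor. So $f/\delta_w$ is regular over $\mathfrak t_\alpha$.

**Step 3: this inclusion is an equality.** We compare Hilbert series, using Macdonald's symmetrizer identity, whose proof we recall.

Identify $K^{G\times\mathbb G_m}(X)$ with $\mathbb Z[q^{\pm1}][\Lambda]$. Here $e^\lambda=[\mathcal O(\lambda)]$, and $q$ records the degree of functions on $\mathfrak g$. Put

$$c_\alpha=\frac{1-qe^\alpha}{1-e^\alpha},\qquad \partial_sf=\frac{f-e^{-\alpha}sf}{1-e^{-\alpha}}.$$

The description of the ideal of $Z_s$ in §3.1 shows that $T_sf=\partial_sf-qe^\rho\partial_s(e^{-\rho}f)$. Equivalently,

$$(T_s+q)f=(1+s)(c_{-\alpha}f).$$

Let $\Sigma=\sum_wq^{N-\ell(w)}T_w$. Pairing $w$ with $sw$ shows that $T_s+q$ is a left factor of $\Sigma$. So $s\Sigma=\Sigma$ for every simple $s$.

Write $\Sigma=\sum_ww\circ a_w$, with uniquely determined rational functions $a_w$. By the invariance just shown, all the $a_w$ are equal. Only the longest element contributes to its own coefficient, which is $\prod_{\alpha>0}c_{-\alpha}$. Thus

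$$\Sigma f=\sum_{w\in W}w\Big(f\prod_{\alpha>0}\frac{1-qe^{-\alpha}}{1-e^{-\alpha}}\Big).$$

The scheme $Z\subset X\times\mathcal B$ is the zero scheme of a regular section of the tangent bundle of $\mathcal B$, linear in $x$. By the Koszul resolution and Weyl's character formula, $\Sigma$ is therefore the operator induced by $\mathcal O_Z$.

For an equivariant kernel $K$, let $\chi_\lambda(K)\in\mathbb Z((q))$ be the graded Euler characteristic of $K\otimes\mathcal O(\lambda,\lambda)$. It depends only on the operator induced by $K$. Hence

$$\chi_\lambda(\mathcal O_Z)=\sum_w\chi_\lambda(\delta_wT_w).$$

So the cokernels $Q_w$ of the inclusions in Step 2 satisfy $\sum_w\chi_\lambda(Q_w)=0$. For $\lambda$ a large multiple of $\rho$, each term has nonnegative coefficients, and is zero only if $Q_w=0$. Thus $F_i/F_{i-1}=\delta_{w_i}T_{w_i}$.

**Step 4: $\epsilon_w$ is surjective.** Apply $\mathbb D$ to the filtration $F_\bullet$. By (3), this gives a filtration of $\mathcal O_Z$ whose successive quotients are the sheaves $T_v^{-1}$, with top quotient $\mathcal O_\Delta$. So the ideal $I\subset\mathcal O_Z$ of $\Delta$ is filtered by the $T_v^{-1}$ with $v\ne1$.

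By Lemma 3.1, $\mathcal H^1(I\star T_w)=0$. The triangle $I\star T_w\to\mathcal O_Z\to T_w$ now shows that $\epsilon_w$ is onto.

Thus $T_w=\mathcal O_{Z_w}$, and $Z_w$ is CM. It is flat over $\mathfrak t$ because its fibres have dimension $d-r$. Finally, by (F4), $\xi_i$ lies in $F_i$ and generates $F_i/F_{i-1}=\delta_{w_i}\mathcal O_{Z_{w_i}}$. ∎

## 4. The degeneration

### 4.1. The special fibre

Let

$$S^+=\{(a,x)\in G\times\mathfrak b:a^{-1}x\in\mathfrak b\}.$$

It maps to $\mathfrak t\times\mathfrak t$ by $(x_{\mathfrak t},(a^{-1}x)_{\mathfrak t})$. Define $S^-$ in the same way using $\mathfrak b^-$.

The map $G\times S^+\to Z$ given by $(g,a,x)\mapsto(gx,gB,gaB)$ is a $B\times B$-torsor, compatible with the maps to $\mathfrak t\times\mathfrak t$. So Proposition 3.2 transfers to $S^+$. It also transfers to $S^-$ **with the same functions $\xi_i$**, because replacing $B$ by $B^-$ preserves lengths and the Bruhat order and changes $\delta_w$ only by a sign.

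Explicitly, the components $S_w^\pm$ are CM of dimension $d+r$. They map into the graph $\{(t,w^{-1}t)\}$, are flat over $\mathfrak t$, and are smooth over $\mathfrak t_{\rm reg}$. Their ideals satisfy

$$I(S_{w_i}^\pm)\,\xi_i\subset(\xi_1,\dots,\xi_{i-1})\quad\text{in }k[S^\pm].\tag{4}$$

**Proposition 4.1.** *The scheme $Y=S^+\times_{\mathfrak t\times\mathfrak t}S^-$ is reduced, CM, and flat over the first factor $\mathfrak t$.*

*Proof.* Put

$$Y_i=S^+_{w_i}\times_{\mathfrak t\times\mathfrak t}S^-_{w_i}=S^+_{w_i}\times_{\mathfrak t}S^-_{w_i}.$$

Both factors are flat over $\mathfrak t$ with CM fibres. So $Y_i$ is flat over $\mathfrak t$ and CM of pure dimension $2d+r$. It is smooth over $\mathfrak t_{\rm reg}$, hence reduced.

Let $J_i=(\xi_1,\dots,\xi_i)\subset k[Y]$, so that $J_0=0$ and $J_m=k[Y]$. By (4), multiplication by $\xi_i$ gives a surjection $k[Y_i]\to J_i/J_{i-1}$. By (F4), restriction to $Y_i$ gives a map $J_i/J_{i-1}\to k[Y_i]$.

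The composite of these two maps is multiplication by $\pm\delta_{w_i}$, which is injective by flatness. So the first map is an isomorphism and the second is injective.

Thus $k[Y]$ is an iterated extension of CM modules of the same pure dimension, each flat over $\mathfrak t$. So it is CM and flat over $\mathfrak t$. It embeds in $\prod_ik[Y_i]$, so it is reduced. ∎

### 4.2. The family

**Lemma 4.2.** *Let $A$ be a Noetherian ring and $z\in A$. Suppose that $A/zA$ is reduced and that $V(z)$ lies in the closure of its complement. Then $z$ is a nonzerodivisor.*

*Proof.* Let $J$ be the ideal of elements killed by a power of $z$. Then $V(J)$ is the closure of the complement of $V(z)$, so $J\subset\sqrt{zA}=zA$. Hence $J=zJ$. A power of $z$ kills $J$, so $J=0$. ∎

**Proposition 4.3.** *The scheme $\mathfrak M$ is CM at $(1,0)$.*

*Proof.* Choose a cocharacter $\gamma$ of $T$ with $m_\alpha=\langle\alpha,\gamma\rangle>0$ for all $\alpha>0$. For $z\in\mathbb A^1$, let $\mathfrak h_z\subset\mathfrak g\oplus\mathfrak g$ be spanned by

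$$(t,t)\quad(t\in\mathfrak t),\qquad (e_\alpha,z^{m_\alpha}e_\alpha),\quad(z^{m_\alpha}e_{-\alpha},e_{-\alpha})\quad(\alpha>0).$$

These spaces form a vector subbundle over $\mathbb A^1$. For $z\neq0$, the space $\mathfrak h_z$ is the graph of $\mathrm{Ad}\,\gamma(z)$. At zero,

$$\mathfrak h_0=\{(x,y)\in\mathfrak b\oplus\mathfrak b^-:x_{\mathfrak t}=y_{\mathfrak t}\}.$$

Define the affine scheme

$$\mathcal Y=\{(z,\mathbf g,\mathbf x)\in\mathbb A^1\times G^2\times\mathfrak g^2:\ \mathbf x\in\mathfrak h_z,\ \mathbf g^{-1}\mathbf x\in\mathfrak h_z\}.$$

Its scheme-theoretic fibre at $z=0$ is $Y$.

For $z\ne0$, write $\mathbf g=(a,b)$ and $\mathbf x=(x,\gamma(z)x)$. The remaining equation says that $a\gamma(z)^{-1}b^{-1}\gamma(z)$ fixes $x$. Hence

$$\mathcal Y|_{z\ne0}\cong\mathbb G_m\times G\times\mathfrak M,\tag{5}$$

and the point $(z,1,0)$ lies over $(1,0)\in\mathfrak M$.

We claim that $Y$ lies in the closure of $\mathcal Y|_{z\ne0}$. The elements

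$$(u_\alpha(c),u_\alpha(z^{m_\alpha}c)),\qquad(u_{-\alpha}(z^{m_\alpha}c),u_{-\alpha}(c))$$

preserve $\mathfrak h_z$ for $z\ne0$, and hence for all $z$. So each $u\in U\times U^-$ is the value at $0$ of a path $u(z)$ in $G^2$ that preserves $\mathfrak h_z$.

Let $(\mathbf g,\mathbf x)\in Y$ lie over $\mathfrak t_{\rm reg}$. Then $\mathbf x=u\cdot(t,t)$ and $\mathbf g^{-1}\mathbf x=u'\cdot(t',t')$ for some $t,t'\in\mathfrak t_{\rm reg}$ and $u,u'\in U\times U^-$. The path

$$z\mapsto\big(z,\ u(z)u^{-1}\mathbf g\,u'u'(z)^{-1},\ u(z)\cdot(t,t)\big)$$

lies in $\mathcal Y$ and passes through the given point. Such points are dense in $Y$, by flatness over $\mathfrak t$. This proves the claim.

By Proposition 4.1 and Lemma 4.2, $z$ is a nonzerodivisor on $\mathcal Y$ with CM quotient. So $\mathcal Y$ is CM at every point of $Y$. The CM locus is open, so it contains $(z,1,0)$ for some $z\ne0$. Now apply (5). ∎

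## 5. Proof of Theorem A and Corollary B

### 5.1. Basic groups

Let $V\subset G$ be the open set on which the map $\phi$ of (F2) is étale. Differentiating its equivariance gives

$$d\phi_g(x-gx)=[x,\phi(g)],$$

where the tangent bundle of $G$ is trivialized by right translations. So $\mathfrak M\cap(V\times\mathfrak g)$ is the scheme-theoretic preimage of $\mathfrak C_{\mathfrak g}$ under $\phi\times\mathrm{id}$.

On $G\times V$, the equation $ghg^{-1}=h$ defines an open subscheme of $\{\phi(ghg^{-1})=\phi(h)\}$, because the diagonal is open in $V\times_{\mathfrak g}V$. We obtain maps

$$(\mathfrak C_G,(1,1))\to(\mathfrak M,(1,0))\to(\mathfrak C_{\mathfrak g},(0,0))\tag{6}$$

that are étale at the marked points.

By Proposition 4.3, $\mathfrak C_{\mathfrak g}$ is CM at the origin. It is a cone, so it is CM everywhere and connected, hence equidimensional.

By (F1), the fibres of the map $\mathfrak C_{\mathfrak g}\to\mathfrak t/W$ defined by $x$ have dimension $d$. So $\dim\mathfrak C_{\mathfrak g}=d+r$. Call an element of $\mathfrak g$ *regular* if its centralizer has dimension $r$.

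**Lemma 5.1.** *Outside a closed subset of $\mathfrak C_{\mathfrak g}$ of codimension at least two, $x$ or $y$ is regular.*

*Proof.* By the fibre dimension just computed, we may assume that the semisimple part of $x$ is some $t\in\mathfrak t_\alpha$. If $\alpha(t)\ne0$, then $x$ is regular.

Otherwise the centralizer of $t$ is $\mathfrak l=\mathfrak t+ke_\alpha+ke_{-\alpha}$, and $x$ is conjugate to $t+e_\alpha$ or to $t$. The first element is regular by (F1).

The remaining pairs lie in $G\cdot((\mathfrak t_\alpha\cap\ker\alpha)\times\mathfrak l)$. This set is irreducible of dimension at most $d+r-1$, and it contains pairs with $y\in\mathfrak t_{\rm reg}$. So its part with $y$ irregular has dimension at most $d+r-2$. ∎

If $x$ or $y$ is regular, the differential of the bracket has rank at least $d-r$, so $\mathfrak C_{\mathfrak g}$ is smooth at $(x,y)$. By Serre's criterion, $\mathfrak C_{\mathfrak g}$ is normal, and hence integral. By (6), $\mathfrak C_G$ is normal and CM at $(1,1)$.

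### 5.2. General Lie algebras

Now let $p$ be zero or pretty good for an arbitrary $G$. Let $G_{ad}$ and $G_{sc}$ be the adjoint and simply connected groups with root system $\Phi$. The bracket and the commutator factor as

$$\mathfrak g^2\to\mathfrak g_{ad}^2\to\mathfrak g_{sc}\to\mathfrak g,\qquad G^2\to G_{ad}^2\to G_{sc}\to G.$$

The middle maps depend only on $\Phi$, and they are products over its irreducible components.

The two torsion conditions say that $G\to G_{ad}$ is smooth and that $G_{sc}\to G$ has étale kernel. Thus $\mathfrak C_{\mathfrak g}$ is smooth and surjective over the zero fibre of $\mathfrak g_{ad}^2\to\mathfrak g_{sc}$. Likewise, near $(1,1)$, the scheme $\mathfrak C_G$ is smooth over the identity fibre of $G_{ad}^2\to G_{sc}$.

Each component of $\Phi$ is the root system of a basic group. Being normal and CM is local in the smooth topology and is preserved by products over $k$. So $\mathfrak C_{\mathfrak g}$ is normal and CM, and so is $\mathfrak C_G$ at $(1,1)$.

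### 5.3. The other points of $\mathfrak C_G$

Let $g,h$ commute. By the Borel–Tits theorem, they lie in a parabolic subgroup whose unipotent radical contains their unipotent parts. Contracting to a Levi factor shows that the orbit closure of $(g,h)$ contains a commuting semisimple pair $(s,t)$. The normal CM locus is open and $G$-stable, so it suffices to treat $(s,t)$.

Let $A$ be the closed diagonalizable subgroup generated by $s$ and $t$, and let $H$ be its centralizer. Then $H$ is smooth and $H^\circ$ is reductive.

By [H, Theorem 1.1], $p$ is zero or pretty good for a connected reductive group exactly when all centralizers of closed subgroup schemes are smooth. This property passes to $H^\circ$, because $Z_H(K)=Z_G(AK)$ for $K\subset H^\circ$. By §5.2, it now suffices to show that

$$G\times\mathfrak C_{H^\circ}\to\mathfrak C_G,\qquad(g,a,b)\mapsto g(sa,tb)g^{-1}$$

is smooth at $(1,1,1)$.

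Let $R\to R/I$ be a small extension of local Artin $k$-algebras. Let $\mathbb Z^2\to G(R)$ be a deformation of $(s,t)$ that lands in $H$ modulo $I$. Then $\mathbb Z^2$ acts on the lifts to $R$ of the base point of $(G/H)(R/I)$. These lifts form an affine space under $I\otimes\mathfrak g/\mathrm{Lie}\,H$.

That module is a sum of nontrivial characters of $\mathbb Z^2$, so its $H^1$ vanishes and the action has a fixed point. Thus an element of $G(R)$ that is trivial modulo $I$ conjugates the deformation into $H(R)$. Since $G$ is smooth, this verifies the infinitesimal criterion. Theorem A follows. ∎

### 5.4. Proof of Corollary B

Let $A_n=\mathbb Z[X,Y]/(XY-YX)$. By §5.1, all its geometric fibres are normal CM domains. Conjugating diagonal pairs gives a morphism

$$GL_{n,\mathbb Z}\times\mathbb A^{2n}\to\operatorname{Spec}A_n.$$

Its source is flat over $\mathbb Z$, and it is dominant on every fibre. So Lemma 4.2 applies with $z$ any prime number.

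Hence each graded piece of $A_n$ is free over $\mathbb Z$. Being flat over $\mathbb Z$ with normal CM fibres, $A_n$ is normal and CM. It embeds in the domain $A_n\otimes\mathbb Q$. ∎

## 6. Proof of Theorem C

Let $G=GL_n$ with $n\ge2$. The canonical module $\omega$ of the normal CM variety $\mathfrak C_n$ consists of the top forms on its smooth locus. We construct an element of $\omega$ that acquires a pole on a smooth variety dominating $\mathfrak C_n$.

**A form of small degree.** Choose a set $\mathcal D$ of $n$ monomials in two variables, closed under taking divisors, whose total degree $e(n)$ is minimal. Thus $e(n)$ is the sum of the first $n$ terms of $0,1,1,2,2,2,3,\dots$. On $\mathfrak t\times\mathfrak t$ put

$$f(s,t)=\det(s_i^at_i^b)_{1\le i\le n,\ (a,b)\in\mathcal D}.$$

This polynomial is nonzero and homogeneous of degree $e(n)$. Adding scalars to $s$ and $t$ acts by unitriangular column operations, so it preserves $f$.

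Where $x$ is regular, $\mathfrak C_n$ has coordinates $(x,c)$ with $y=\sum_{j<n}c_jx^j$. There we can write $x^ay^b=\sum_{j<n}M_{(a,b),j}\,x^j$ with regular coefficients. Define

$$\eta=\det(M)\,dx\wedge dc,$$

where $dx$ and $dc$ are the coordinate volume forms.

Pull back along the étale map $G/T\times\mathfrak t_{\rm reg}^2\to\mathfrak C_n$. Let $\delta$ be the Vandermonde determinant and $\mu$ a suitably normalized invariant volume form on $G/T$. Up to sign, $dx=\delta(s)^2\mu\wedge ds$ and $\det M=f/\delta(s)$. Also $dt=\pm\delta(s)\,dc$ modulo the $ds_i$. Therefore $\eta$ pulls back to

$$\pm f(s,t)\,\mu\wedge ds\wedge dt.\tag{7}$$

The same construction on the locus where $y$ is regular gives the same expression. So $\eta\in\omega$ by Lemma 5.1. By (7), $\eta$ is invariant under conjugation and under adding scalars, and it has degree $2n+e(n)$ under dilation.

**A divisor over $\mathfrak C_n$.** Split matrices into blocks of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$, and put $l=\lfloor n^2/4\rfloor$. Let $\sigma_z$ act on both matrices by

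$$\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}\mapsto\begin{pmatrix}zx_{11}&x_{12}\\z^2x_{21}&zx_{22}\end{pmatrix}.$$

For $z\ne0$ this is dilation by $z$ composed with a conjugation. It extends to $z=0$.

For $v=(a,b_1,b_2)\in\mathbb A^{l+2}$, let $\tau_v$ conjugate by $\begin{pmatrix}1&0\\a&1\end{pmatrix}$ and add the scalars $b_1,b_2$ to $x,y$. Then $\sigma_z\tau_v=\tau_{zv}\sigma_z$, so these maps define an action of $\mathbb G_m\ltimes\mathbb G_a^{l+2}$.

This action is infinitesimally free where $x$ is regular semisimple. Indeed, a Lie algebra element $(\lambda,a,b_1,b_2)$ moves $x$ by $\lambda x+b_1$ modulo $[\mathfrak g,x]$. Suppose it fixes $(x,y)$. Since $\mathfrak g=\mathfrak g_x\oplus[\mathfrak g,x]$, we get $\lambda=b_1=0$. The nilpotent matrix defined by $a$ then commutes with $x$, so $a=0$. Finally $b_2=0$.

Choose a smooth irreducible transversal $Q$ to the orbit at such a point. The map $(z,v,u)\mapsto\sigma_z\tau_v(u)$ on $\mathbb G_m\times\mathbb A^{l+2}\times Q$ is generically étale. By semi-invariance, it pulls $\eta$ back to

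$$z^{2n+e(n)}\,\frac{dz}z\wedge dv\wedge\eta_Q,$$

for a nonzero top form $\eta_Q$ on $Q$. Substituting $v/z$ for $v$ gives a generically étale **morphism**

$$\Theta:\mathbb A^1\times\mathbb A^{l+2}\times Q\to\mathfrak C_n,\qquad\Theta(z,v,u)=\tau_v\sigma_z(u),$$

which satisfies

$$\Theta^*\eta=z^{\kappa(n)}\frac{dz}z\wedge dv\wedge\eta_Q,\qquad\kappa(n)=2n-2+e(n)-\lfloor n^2/4\rfloor.\tag{8}$$

We have $e(21)=70$, so $\kappa(21)=40+70-110=0$. If $j$ is the largest integer with $j(j+1)/2\le n$, then

$$\kappa(n+1)-\kappa(n)=2+j-\lfloor(n+1)/2\rfloor.$$

For $n\ge21$ we have $j\ge6$ and $n/2\ge7j/4>j+2$. Hence $\kappa(n)<0$ for all $n\ge22$.

**Characteristic zero.** If $\mathfrak C_n$ had rational singularities, then $\eta$ would be regular on a resolution, by Kempf's criterion. By properness, $\Theta$ lifts to the resolution at the generic point of $\{z=0\}$. So $\Theta^*\eta$ would have no pole there. This contradicts (8) for $n\ge21$.

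The non-rational locus is a closed cone, so it contains the origin. The scheme $\mathrm{Quot}^n_{\mathbb A^2}(\mathcal O^{\oplus a})$ is the free $GL_n$-quotient of the open subscheme of $\mathfrak C_n\times(k^n)^a$ where the $a$ vectors generate $k^n$ under $x$ and $y$. For $a\ge n$, this subscheme has points over the origin.

The completed local ring at a quotient supported at one point is the same for any smooth surface and any locally free sheaf of rank $a$. This proves (1).

**Positive characteristic.** For a rational top form $\zeta$ on $\mathfrak C_n$, put

$$o(\zeta)=1+\mathrm{ord}_{z=0}\,\Theta^*\zeta.$$

Since $\omega$ is finitely generated and $\Theta$ is a morphism, $o$ attains a minimum $o_0$ on $\omega$. For $n\ge22$, equation (8) gives $o_0<0$.

The Cartier operator $C:F_*\omega\to\omega$ commutes with generically étale pullback. Its formula in local coordinates gives $o(C\zeta)\ge o(\zeta)/p$. Every element in its image therefore has $o\ge o_0/p>o_0$, so $C$ is not surjective.

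By local duality, Frobenius is not injective on the top local cohomology at some closed point. This proves (2). ∎
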